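\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfA}{\mathsf A}
\newcommand{\sfI}{\mathsf I}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sff}{\mathsf f}
\newcommand{\sfp}{\mathsf p}
\newcommand{\iu}{\mathbf i}
\newcommand{\unit}{\mathbf 1}
\newcommand{\hGamma}{\widehat\Gamma}
\newcommand{\tC}{\widetilde C}
\newcommand{\tch}{\widetilde{\operatorname{ch}}}
\newcommand{\inv}{\operatorname{inv}}
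\newcommand{\ev}{\operatorname{ev}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\orb}{{\rm orb}}
\newcommand{\tr}{{\rm tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Integral mirror symmetry for toric complete intersections]
{The $\hGamma$-integral structure and mirror symmetry for toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\hGamma$-integral structure in quantum cohomology agrees with the topological lattice of the Landau-Ginzburg mirror for complete intersections of nef Cartier divisors in projective toric orbifolds. No positivity of the first Chern class is assumed. The result covers the whole topological $K$-group and the whole orbifold cohomology, and it matches the pairings and the Stokes filtrations. For Batyrev-Borisov pairs it gives an isomorphism of polarized variations of Hodge structure over $\Z$.
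\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Hodge-theoretic mirror symmetry compares the quantum connection of an orbifold $Y$ with the Gauss-Manin connection of its mirror. The latter carries a lattice of topological origin. Iritani \cite{I09} and Katzarkov-Kontsevich-Pantev \cite{KKP} proposed that the corresponding lattice for $Y$ consists of the flat sections
\[
\cZ(E)=(2\pi)^{-\dim Y/2}L(\tau,z)z^{-\mu}z^{c_1(Y)}
\bigl(\hGamma_Y\cup(2\pi\iu)^{\deg/2}\inv^*\tch(E)\bigr),
\]
where $E$ runs over the topological $K$-group. The main theorem of \cite{I09} confirms this for weak Fano toric orbifolds. In this paper we prove it for complete intersections of any codimension $c\ge0$ and any Kodaira dimension. Neither $E$ nor the cohomology class paired with $\cZ(E)$ has to come from the ambient space.

The mirror of $Y$ is a toric orbifold $\check X$ with a function $W=\sum_i q_iy^{b_i}$. When $c=0$, $\check X$ is a torus. The natural lattice is the relative $K$-group
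\[
K^*(\check X,W)=K^*\bigl(\check Z,\check Z\cap\{\Re W\le-\tfrac14\}\bigr),
\qquad \check Z=\{|q_iy^{b_i}|\le1\text{ for all }i\}.
\]
In the semi-positive case, which generalizes the weak Fano hypothesis of \cite{I09}, this is $K^*(\check X,\{\Re W\ll0\})$. In general the domain $\check Z$ discards the critical points that escape to infinity in the large radius limit. An element of this group has oscillatory periods $\Pi_\eta$, where $\eta$ is a monomial differential form on a toric substack of the inertia stack of $\check X$.

\begin{theorem}[Theorems \ref{thm:T}, \ref{thm:main}, \ref{thm:stokes}]
\label{thm:intro}
Let $Y$ be a smooth complete intersection of nef Cartier divisors in a projective toric orbifold. For $q$ near the large radius limit there is an isomorphism of abelian groups
\[
\T\colon K^*(Y)\cong K^{*+\dim Y}(\check X,W)
\]
with the following properties.

{\rm(a)} The mirror isomorphism $\eta\mapsto\Upsilon_\eta$ of Section \ref{subsec:mir}, whose image spans $H^*_\orb(Y)$, identifies the two integral structures: for all $E\in K^*(Y)$,
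\[
\Pi_\eta(\T E)=\bigl(\Upsilon^\tr_\eta(q,-z),\cZ(E)(\tau(q),z)\bigr)_\orb+O(e^{-1/(5z)})
\qquad(z\searrow0).
\]
Here $\tau(q)$ is the mirror map and $\tr$ denotes truncation of a possibly divergent series. In the semi-positive case there is no truncation and no error term.

{\rm(b)} $\T$ turns tensoring by toric line bundles into monodromy. It preserves the Euler pairing up to a fourth root of unity on each of $K^0(Y)$ and $K^1(Y)$.

{\rm(c)} $\T$ identifies the Stokes filtration of the quantum connection with the filtration by sublevel sets of $\Re W$. In particular the Stokes filtration is defined over $K^*(Y)\otimes\Q$.
\end{theorem}

The error term in (a) is exponentially smaller than every non-zero flat section, so (a) determines $\T$ modulo torsion. Part (c) is the compatibility of Stokes data with the rational structure predicted in \cite{KKP}. For Calabi-Yau complete intersections we obtain the following.

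\begin{theorem}[Theorem \ref{thm:CY}]
Let $Y$, $\check Y_q$ be a Batyrev-Borisov mirror pair of Calabi-Yau orbifolds. Then $\T\colon K^*(Y)\cong K^{*+\dim Y}(\check Y_q)$ takes the A-model Hodge filtration at $\tau(q)$ to the Hodge filtration of $\check Y_q$. For smooth threefolds with $b_1=0$, the A-model variation with lattice $K^0(Y)/\text{\rm torsion}$ is isomorphic to the polarized variation $H^3(\check Y_q,\Z)/\text{\rm torsion}$.
\end{theorem}

We construct $\T$ by T-duality in twisted $K$-theory. The decomposition theorem reduces (a) to a family of non-compact toric orbifolds, one for each face of a cone. There we compute the periods with Brion's formula.

The closest earlier work is Iritani's \cite{I11}. It treats the ambient part of the cohomology of weak Fano complete intersections. For Calabi-Yau hypersurfaces it matches the classes pulled back from the toric orbifold with vanishing cycles; for the quintic these classes have index $25$ in $K^0(Y)$. The central charge formula goes back to Hosono \cite{Hosono} and Borisov-Horja \cite{BH}. Other derivations are given in \cite{AGIS,AFW,Han,Ya}, and Stokes structures of Fano examples are determined in \cite{FZ,SS}. Mirror isomorphisms over $\C$ for toric stacks without positivity are in \cite{CCIT3}, and \cite{I20} raises the problem of removing the weak Fano hypothesis from results that use the lattice. The isomorphism of $K$-groups of mirror pairs is discussed as an open problem by Treumann \cite{Tr}. For threefold hypersurfaces it was checked case by case in \cite{BK}.

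Several ingredients are borrowed. The dual Landau-Ginzburg models are Clarke's \cite{Cl}; Harder-Lee \cite{HL} proved the duality of their Hodge numbers. The decomposition by faces is modelled on Borisov-Mavlyutov \cite{BM}, and the T-duality transformation is that of \cite{BEM,BS}. Proposition \ref{prop:corr} is a form of quantum Serre duality \cite{IMM,Sh} with arbitrary insertions. The convergence argument adapts \cite{I07}.

We do not treat quantum parameters $\tau$ outside the ambient cohomology. Unlike \cite{I09}, we assume that the toric orbifold has trivial generic stabilizer.

Section 2 recalls the $\hGamma$-integral structure and Section 3 describes the mirror. In Section 4 we construct $\T$. Section 5 contains the mirror isomorphism and the main theorem, and Section 6 the applications to Stokes and Hodge filtrations. Three technical proofs are postponed to the Appendix.

Cohomology has complex coefficients and includes the odd part. The $K$-group of an orbifold is the equivariant $K$-group of a presentation as a quotient by a compact torus. The orbifold Chern character $\tch$ is then an isomorphism over $\C$ \cite{AR}.

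\medskip
\noindent{\bf Notation}
\smallskip

\begin{tabular}{ll}
$\iu$ & $\sqrt{-1}$\\
$I\cX$, $\inv$ & inertia stack of $\cX$ and its involution\\
$\{x\}$ & fractional part of $x$\\
$T^m$, $T_N$ & the compact tori $\R^m/\Z^m$, $N_\R/N$
\end{tabular}

\section{Integral structure for toric complete intersections}

\subsection{Toric complete intersections}
Let $\PP$ be a projective toric orbifold, given by a complete simplicial fan in a lattice $\bar N$ and a lattice vector on each ray. Let $\bar b_1,\dots,\bar b_{m_0}\in\bar N$ consist of these vectors and of arbitrary \emph{extra} vectors. The extra vectors provide directions in big quantum cohomology. Let $V_1,\dots,V_c$ be nef line bundles pulled back from the coarse moduli space. Let $\Delta_k$ be a lattice polytope of $V_k$ and put $\varphi_k(v)=-\min_{a\in\Delta_k}\langle a,v\rangle$. We let $Y\subset\PP$ be the zero locus of a transverse section of $V=\bigoplus V_k$. All such $Y$ are deformation equivalent.

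The total space $X$ of $V^\vee$ is a toric orbifold of dimension $n=\dim Y+2c$. Its lattice is $N=\bar N\oplus\Z^c$, and its ray vectors are among
\[
b_i=(\bar b_i,\varphi_1(\bar b_i),\dots,\varphi_c(\bar b_i))\quad(i\le m_0),
\qquad b_{m_0+k}=(0,e_k).
\]
Put $m=m_0+c$. The fan $\Sigma$ of $X$ has convex support $C=\{(v,t): t_k\ge\varphi_k(v)\}$. We identify its cones with subsets of $\{1,\dots,m\}$. The toric divisor classes are $D_i$, with $D_i=0$ for extra vectors and $D_{m_0+k}=-c_1(V_k)$. For $v\in C\cap N$, let $[v]\in\Q_{\ge0}^m$ be the co-ordinates of $v$ in a cone of $\Sigma$ containing it.

\subsection{$\hGamma$-integral structure}
Write an even class $\tau\in H^*_\orb(Y)$ as $\tau_{0,2}+\tau'$, where $\tau_{0,2}$ is the $H^2(Y)$-component. The fundamental solution is defined by
\[
(L(\tau,z)\alpha,\beta)_\orb=(e^{-\tau_{0,2}/z}\alpha,\beta)_\orb
-\!\!\sum_{(d,k)\ne(0,0)}\!\!\frac{e^{\langle\tau_{0,2},d\rangle}}{k!}
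\Bigl\langle\frac{e^{-\tau_{0,2}/z}\alpha}{z+\psi},\beta,\tau',\dots,\tau'\Bigr\rangle_{0,k+2,d}.
\]
It satisfies $(z\partial_\phi+\phi\,\circ_\tau)L=0$, and $L(\tau,-z)$ is adjoint to $L(\tau,z)^{-1}$; see \cite[Section 2.3]{I09}. Let $\rho=c_1(Y)$, and let $\mu$ act on $H^k_\orb(Y)$ by $(k-\dim Y)/2$. On each sector the $\hGamma$-class is $\prod\Gamma(1-a+x)$, where $x$ runs over the Chern roots of $TY$ and the stabilizer acts on the root $x$ by $e^{2\pi\iu a}$, $0\le a<1$. For $E,E'\in K^*(Y)$ set
\begin{gather}
\Psi(E)=(2\pi)^{-\dim Y/2}\,\hGamma_Y\cup(2\pi\iu)^{\deg/2}\inv^*\tch(E),
\qquad \cZ(E)=Lz^{-\mu}z^\rho\Psi(E),\notag\\
\chi(E,E')=(e^{\pi\iu\rho}\Psi(E),e^{\pi\iu\mu}\Psi(E'))_\orb
=(\cZ(E)(e^{\pi\iu}z),\cZ(E')(z))_\orb. \label{eq:chi}
\end{gather}
Here $\deg$ is the degree on $IY$ without age shift, and a square root of $2\pi\iu$ is fixed. On $K^0(Y)$, $\chi(E,E')$ is the Euler characteristic of $E'^\vee\otimes E$ \cite[Section 2.4]{I09}. We use $\rho,\mu,\Psi$ for other orbifolds as well.

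\section{Landau-Ginzburg mirror of toric complete intersections}

\subsection{Dual Landau-Ginzburg models}
Let $M=N^*$. The dual cone $C^\vee$ is generated by the polytopes $\Delta_k\times\{e_k^*\}$. Let $a_1,\dots,a_l$ be their lattice points. Let $\check\Sigma$ be the fan over a regular triangulation of the convex hull of the $a_j$, with vertices among the $a_j$, and let $\check X$ be its toric orbifold. We consider the regular functions
\[
f=\sum_j u_jx^{a_j}\ \text{ on }X,\qquad W=\sum_i q_iy^{b_i}\ \text{ on }\check X.
\]

For $h\in\R^m$, let $\phi_h$ be the piecewise linear function on $\Sigma$ with value $h_i$ at each ray vector $b_i$. The \emph{extended K\"ahler cone} $\tC$ is the open cone of those $h$ for which $\phi_h$ is strictly convex and $\phi_h(b_i)<h_i$ for the extra vectors. The model is \emph{semi-positive} if $(1,\dots,1)$ lies in the closure of $\tC$. This means that $c_1(\PP)-c_1(V)$ is nef and that the extra vectors have age at most one.

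Let $e_0$ be a common multiple of the orders of the stabilizers of $X$. Put
\[
\D=\{d\in e_0^{-1}\Z^m: h\cdot d\ge0\text{ for all }h\in\tC\}.
\]
Fix $h\in\tC\cap e_0\Z^m$ and write $|d|=h\cdot d$. A \emph{power series in $q$} is a series in the monomials $q^d$, $d\in\D$. We let $q$ vary in
\[
U=\{q\in(\C^*)^m:-\log|q|\in Rh+\tC\},
\]
so that $|q^d|\le e^{-R|d|}$. The number $R$ is large, and may depend on the finitely many series under discussion. The coefficients $u$ are taken in the analogous domain for $\check\Sigma$. Branches of $\log q$ and $\log u$ are always chosen.

\subsection{$K$-group of a Landau-Ginzburg model}
Let $(\cX,g)$ be $(X,f)$ or $(\check X,W)$. Let $w_i$ be the terms of $g$, coefficients included, and let $\|w\|=\max|w_i|$. The map $w$ is proper because $C$ and $C^\vee$ are generated by the $b_i$ and the $a_j$. Put
\begin{gather*}
Z=\{\|w\|\le1\},\qquad A^\pm=Z\cap\{\pm\Re g\ge\tfrac14\},\\
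\partial^-=Z\cap\bigcup_i\{|w_i|=1,\ \Re w_i\le0\},\qquad \partial^+=\partial Z\setminus\partial^-.
\end{gather*}
We write $\check Z$ for this domain in $\check X$ when both models occur. The next lemma is proved in Appendix \ref{app:flow}.

\begin{lemma}\label{lem:flow}
Fix a small $\delta>0$ and let $R$ be large.

{\rm(i)} Where $\|w\|\le2$, the set $\{i:|w_i|\ge\delta\}$ is a cone of the fan of the other model.

{\rm(ii)} For each sign, the identity of $Z$ is homotopic to a map sending $A^\pm\cup\partial^\pm$ into $A^\pm\cap\partial^\pm$. The homotopy preserves the torus orbits, $\partial^\pm$, and the sets $\{\pm\Re g\ge a\}$ for $a\le\frac14$.

{\rm(iii)} Suppose that $g=f$, or that $g=W$ is semi-positive. Then $(Z,A^-)$ is weakly equivalent to $(\cX,\{\Re g\le-a\})$ for all $a\ge\frac14$, and the same holds on any union of orbits. The restriction of $g$ to an orbit has no critical point with $\|w\|\ge1$.
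\end{lemma}

\begin{definition}
We set $K^*(\cX,g)=K^*(Z,A^-)\cong K^*(Z,\partial^-)$. We use the same notation for cohomology, for $I\cX$, and for unions of orbits.
\end{definition}

Let $S\subset I\cX$ be an orbit closure. By (i), $S\cap Z$ is a compact orbifold with corners. Lefschetz duality and (ii) give
\[
H^*(S,g)\cong H_*(S\cap Z,\partial^+)\cong H_*(S\cap Z,A^+).
\]
We call the image of a class its \emph{dual cycle}. Applying the same duality to $\partial^-\cup\{\Re g\le a\}$, for $|a|<\frac14$, we find:
\begin{equation}\label{eq:support}
\parbox{0.8\textwidth}{a class vanishes on the pair $(\{\Re g\le a\},A^-)$ if and only if its dual cycle has a representative in $\{\Re g>a\}$.}
\end{equation}
Duality also gives a perfect pairing of $H^*(S,-g)$ with $H^*(S,g)$. These groups form local systems in the coefficients of $g$, as we shall see in Section \ref{subsec:twisted}. Let $\rot$ be parallel transport along $e^{-\pi\iu t}g$, $0\le t\le1$. The Euler pairing on $K^*(\cX,g)$ is
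\[
\chi(E,E')=(e^{\pi\iu\rho}\rot\Psi(E),e^{\pi\iu\mu}\Psi(E'))_\orb.
\]

The function $f$ is linear on the fibers of $X$, so it is a section of $V$. By (iii) and homogeneity its critical points lie on the zero section. Hence this section is transverse, and we take $Y$ to be its zero locus. The set $\{\Re f<0\}$ is a bundle of half-spaces over $\PP\setminus Y$. Thus the Thom isomorphism gives
\begin{equation}\label{eq:dimred}
K^*(Y)\cong K^*(\PP,\PP\setminus Y)\cong K^*(X,f),\qquad H^*(IY)\cong H^{*+2c}(IX,f).
\end{equation}
We denote both maps by a tilde.

\begin{lemma}\label{lem:dimred}
We have $\Psi(\tilde E)=\iu^c\bigl(e^{-\pi\iu c_1(V)}\Psi(E)\bigr)^\sim$ and $\chi(\tilde E,\tilde E')=\chi(E,E')$.
\end{lemma}
\begin{proof}
Stabilizers act trivially on $V$. The first formula therefore follows from Riemann-Roch for the Thom class and the identity
\[
\Gamma(1-x)\,\frac{1-e^{-2\pi\iu x}}{2\pi\iu x}=\frac{e^{-\pi\iu x}}{\Gamma(1+x)}.
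\]
Transversally to $Y$ we have $f=\sum p_ks_k$, with $p_k$ fiber co-ordinates. The Thom classes for $\pm f$ are represented by $\{s=\pm\bar p\}$. These meet transversally with sign $(-1)^c$. So the pairing on $(IX,\pm f)$ is $(-1)^c$ times the Poincar\'e pairing of $IY$. The second formula follows, since $e^{\pi\iu\mu}$ anticommutes with $c_1(V)$.
\end{proof}

\subsection{Faces and periods}\label{subsec:faces}
Let $\pi\colon X\to X_0$ and $\check\pi\colon\check X\to\check X_0$ be the affinizations. They are proper. A face $F$ of $C$, of dimension $r$, determines torus orbits $O_F\subset X_0$ and $\check O_F\subset\check X_0$ of dimensions $n-r$ and $r$. The cones of $\Sigma$ in $F$ define a semi-projective toric orbifold $X_F$ with lattice $N_F=N\cap\R F$. The cones of $\check\Sigma$ in the dual face define $\check X_F$ in the same way. After choosing a complement of $N_F$, we have open subsets
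\[
X_F\times O_F\subset X,\qquad \check O_F\times\check X_F\subset\check X.
\]
Here $\pi^{-1}(O_F)$ is the product of $O_F$ with the \emph{core} of $X_F$, the union of its compact orbit closures. The same holds for $\check\pi$.

We use the following standard facts; see \cite{HS}. The orbifold $X_F$ retracts to its core. The space $H_c^*(IX_F)$ is spanned by classes of compact orbit closures. The cohomology of each sector is generated by divisors, so line bundles span $K^*(X_F)_\C$. Restriction over $O_F$ and $\check O_F$ gives maps $E\mapsto E|_F$:
\begin{align*}
K^*(X,f)&\to K^*(X_F)_\C\otimes K^*(O_F,f)_\C,\\
K^*(\check X,W)&\to K^*(\check O_F,W)_\C\otimes K^*(\check X_F)_\C.
\end{align*}

\begin{definition}
Let $v$ be a lattice point in the relative interior of $F$, and let $B\subset I\check X_F$ be a compact orbit closure. Let $\omega_F=\bigwedge d\log y_k$ be the invariant volume form of $\check O_F$. The associated \emph{toric form} is $\eta=y^v\omega_F$, regarded as an $r$-form on the closure $S\subset I\check X$ of $\check O_F\times B$. The \emph{period} of $\check E\in K^*(\check X,W)$ is
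\[
\Pi_\eta(\check E)=(2\pi z)^{-r/2}\int_\Gamma e^{-W/z}\eta,\qquad z>0,
\]
where $\Gamma$ is the $r$-dimensional part of the dual cycle of $\tch(\check E)|_S$.
\end{definition}

The function $y^v$ vanishes on the complement of $\check O_F\times B$ in $S$. Hence $\eta$ is holomorphic on $S$ and pulls back to zero on that complement. The integrand is closed, so $\Pi_\eta$ is well defined modulo $O(e^{-1/(5z)})$. In the semi-positive case we prolong $\Gamma$ to a cycle of rapid decay, using Lemma \ref{lem:flow} (iii), and $\Pi_\eta$ is defined exactly. The functionals $\Pi_\eta$ span the \emph{B-model $D$-module}, and $K^*(\check X,W)$ is its integral structure. For $c=0$ and weak Fano data these are the objects of \cite[Section 3.3]{I09}.

\section{T-duality}

\begin{theorem}\label{thm:T}
There are isomorphisms, flat in $\log q$ and $\log u$,
\begin{gather*}
\T\colon K^*(X,f)\to K^{*+n}(\check X,W),\\
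\T_F\colon K^*(X_F)\to K^{*+r}(\check O_F,W),\qquad
\check\T_F\colon K^*(\check X_F)\to K^{*+n-r}(O_F,f)
\end{gather*}
with the following properties.

{\rm(a)} For $D\in\Z^m$ we have $\T_{\log q}(\cO(D)\otimes E)=\T_{\log q-2\pi\iu D}(E)$. The same holds for $\T_F$, and for $\check\T_F$ with $u$ in place of $q$.

{\rm(b)} For real $\log q$ and $\log u$, the classes $\T_F(\cO)$ and $\check\T_F(\cO)$ are the Thom classes of the positive real loci.

{\rm(c)} $(\T E)|_F=\pm(\T_F\otimes\check\T_F^{-1})(E|_F)$, with a sign depending only on $F$.
\end{theorem}

We also write $\T$ for the composition with \eqref{eq:dimred}. The rest of this section proves the theorem.

\subsection{A common base}
Let $\cK$ be the simplicial complex of pairs $\kappa=(\sigma,\check\sigma)\in\Sigma\times\check\Sigma$ such that $\langle a_j,b_i\rangle=0$ for $i\in\sigma$, $j\in\check\sigma$. Let $\cK_F$ be the subcomplex where $\sigma$ lies in $F$ and $\check\sigma$ in the dual face. It is the join of the fans of $X_F$ and $\check X_F$.

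A \emph{panelled space} is a CW complex $P$ with subcomplexes $P_i$ ($i\le m$) and $P^j$ ($j\le l$), such that the panels through each point $p$ form a simplex $\kappa(p)\in\cK$. Maps are required to send each panel into the corresponding one. We call $P$ \emph{universal} for a subcomplex $\cK'$ if the intersection of the panels indexed by $\kappa$ is contractible for $\kappa\in\cK'$, and empty otherwise. By induction on cells, a panelled space with all $\kappa(p)\in\cK'$ maps to a universal one, uniquely up to homotopy. The cone over the barycentric subdivision of $\cK'$ is a finite universal space.

Let $Q\subset Z$ be the non-negative real locus in $X$. Its panels are the toric divisors $Q_i$ and the sets $Q^j=\{|w_j|=1\}$. Define $\check Q\subset\check Z$ with the two kinds of panels exchanged.

\begin{lemma}\label{lem:universal}
$Q$ and $\check Q$ are universal for $\cK$. Their parts over $O_F$ and $\check O_F$ are universal for $\cK_F$.
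\end{lemma}
\begin{proof}
By Lemma \ref{lem:flow} (i), $Q$ is a manifold with corners and $\kappa(p)\in\cK$. The face indexed by $(\sigma,\check\sigma)\in\cK$ is homotopy equivalent to its part in the torus orbit of $\sigma$. In logarithmic co-ordinates this part is a convex polyhedron. It is non-empty because the heights $-\log|u_j|$ induce the triangulation $\check\Sigma$. Over $O_F$, a face is the product of such a polyhedron with the union of the bounded faces of a pointed polyhedron, and this union is contractible. The same argument applies to $\check Q$.
\end{proof}

Let $G=T^m\times T^l$. An element $(s,s')$ acts on $T_N$ by translation by $-\sum s_ib_i$, and on $T_M$ by $-\sum s'_ja_j$. Let $\hat P$ be the quotient of $P\times G$ in which $G_\kappa=T^\sigma\times T^{\check\sigma}$ is collapsed over points with $\kappa(p)=\kappa$. Put
\[
Z(P)=[((\hat P/T^l)\times T_N)/T^m],\qquad \check Z(P)=[((\hat P/T^m)\times T_M)/T^l].
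\]
Their points are represented by pairs $(p,t)\in P\times T_N$ and $(p,\check t)\in P\times T_M$. Write $2\pi\alpha=\Im\log q$ and $2\pi\beta=\Im\log u$. Let $Z^\circ(P)\subset Z(P)$ be the open set on which
\[
\langle a_j,t\rangle+\beta_j\in(-\tfrac14,\tfrac14)+\Z\quad\text{whenever }p\in P^j.
\]
Define $\check Z^\circ(P)$ in the same way, using $b_i$ and $\alpha_i$.

Polar co-ordinates identify $Z$ with $Z(Q)$, and $\partial^-$ with the complement of $Z^\circ(Q)$. These pairs are functorial in the panelled space. By Lemma \ref{lem:universal}, for any finite universal $P$,
\[
K^*(X,f)=K^*_c(Z^\circ(P)),\qquad K^*(\check X,W)=K_c^*(\check Z^\circ(P)).
\]
On both sides, the map $|_F$ is restriction to a subcomplex universal for $\cK_F$.

\subsection{Twisted $K$-theory}\label{subsec:twisted}
We use twisted equivariant $K$-theory, with its exact sequences and push-forwards, as in \cite{FHT}. For a finite panelled space $P$ put
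\[
\cE=[(\hat P\times T_N)/G],\quad \check\cE=[(\hat P\times T_M)/G],\quad
\hat\cE=[(\hat P\times T_N\times T_M)/G].
\]
Over the open set $U_\kappa=\{p:\kappa(p)\subset\kappa\}$ we may replace $G$ by $G_\kappa$, and $\hat P$ by the image of $U_\kappa\times G_\kappa$. On this chart, a \emph{twisted bundle} on $\cE$ is a $(T^\sigma\times\R^{\check\sigma})$-equivariant bundle on which $k'\in\Z^{\check\sigma}$ acts by $\exp(-2\pi\iu\sum k'_j\langle a_j,t\rangle)$. This function is $T^\sigma$-invariant because $\kappa\in\cK$. So it defines a central extension of the action groupoid by $U(1)$.

These extensions are compatible with passing to a smaller $\kappa$, and $U_\kappa\cap U_{\kappa'}=U_{\kappa\cap\kappa'}$. Hence they glue to a twist on $\cE$. On $\check\cE$ we let $k\in\Z^\sigma$ act by $\exp(-2\pi\iu\sum k_i\langle\check t,b_i\rangle)$. Denote the twisted groups by $K^*_{\rm tw}$.

\begin{lemma}\label{lem:j}
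There are isomorphisms $j_\beta\colon K_c^*(Z^\circ(P))\to K^*_{\rm tw}(\cE)$ and $\check\jmath_\alpha\colon K_c^*(\check Z^\circ(P))\to K^*_{\rm tw}(\check\cE)$, compatible with restriction to subcomplexes. Adding an integer vector to $\beta$ or $\alpha$ multiplies the map by the corresponding character of $G$.
\end{lemma}
\begin{proof}
On a chart, consider the locus where each $-\langle a_j,t\rangle$, $j\in\check\sigma$, has a lift $\vartheta_j\in\R$ with $|\vartheta_j-\beta_j|<\frac14$. There we let $\R^{\check\sigma}$ act on the trivial line with weights $\vartheta_j$. These lines glue to a twisted line bundle on the preimage of $Z^\circ(P)$ in $\cE$. Define $j_\beta$ by pulling back, tensoring with this line bundle, and extending by zero. The last assertion is then clear.

The map $j_\beta$ commutes with the exact sequences of subcomplexes, and everything is a product over an open cell. So it suffices to treat $P=\{p\}$. Decomposition by weights gives
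\begin{equation}\label{eq:cover}
K^*_{\rm tw}(\cE)=K^*_{T^\sigma,c}(\tilde T),\qquad
\tilde T=\{(t,\vartheta)\in T_N\times\R^{\check\sigma}:\vartheta_j\equiv-\langle a_j,t\rangle\}.
\end{equation}
The $a_j$, $j\in\check\sigma$, are linearly independent, so $\tilde T\to\R^{\check\sigma}$ is an equivariantly trivial bundle. The map $j_\beta$ is extension by zero from the preimage of an open cube. Hence it is an isomorphism.
\end{proof}

The proof applies equally to families over a cube of parameters. Thus the groups $K^*(\cX,g)$ form local systems, and $j_\beta$, $\check\jmath_\alpha$ are flat.

Let $\cP$ be the Poincar\'e bundle on $T_N\times T_M$, with the connection $d-2\pi\iu\langle\check t,dt\rangle$. Its holonomy is $e^{2\pi\iu\langle\check t,b\rangle}$ along $b\in N$ and $e^{-2\pi\iu\langle a,t\rangle}$ along $a\in M$. For $\kappa\in\cK$, parallel transport lifts the action of $\R^\sigma\times\R^{\check\sigma}$ to $\cP$, because the curvature vanishes on the orbits. By the holonomy formulas, tensoring with $\cP$ changes the twist pulled back from $\cE$ into the twist pulled back from $\check\cE$. We obtain
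\[
\Phi\colon K^*_{\rm tw}(\cE)\to K^{*+n}_{\rm tw}(\check\cE)
\]
by pulling back to $\hat\cE$, tensoring with $\cP$, and pushing forward along the invariantly framed fiber $T_N$. It is linear over the representation ring of $G$ and commutes with restriction to subcomplexes. It commutes with external products up to sign.

\begin{lemma}\label{lem:Phi}
$\Phi$ is an isomorphism.
\end{lemma}
\begin{proof}
We first compute $\Phi$ in two cases, up to sign.

(1) Suppose that all $P^j$ are empty. Then $\Phi(1)$ is the index of the family of Dirac operators on $T_N$ coupled to $\cP$. On the Fourier mode $a\in M$ the operator is Clifford multiplication by $2\pi(a-\check t)$, and $\R^m$ acts with weights $\langle a-\check t,b_i\rangle$. So $\Phi(1)$ is the Thom class of $\{\check t=0\}$, with weight zero.

(2) Suppose that all $P_i$ are empty. Let $t_0\in T_N$ satisfy $\langle a_j,t_0\rangle=0$ whenever $P^j\neq\emptyset$. By the projection formula, the Thom class of $\{t=t_0\}$ with weight zero is sent to the flat line bundle $\cP|_{t=t_0}$.

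As in Lemma \ref{lem:j}, we may now assume that $P$ is a point, of type $(\sigma,\check\sigma)$. Split the flag $N\cap\R\sigma\subset N\cap\check\sigma^\perp\subset N$. By \eqref{eq:cover}, the groups on both sides are $K$-groups of products of tori, vector spaces, finite sets and classifying stacks of finite groups. So external products reduce us to three cases.

If $\sigma$ and $\check\sigma$ are empty, $\Phi$ is the Fourier-Mukai isomorphism of dual tori. If $\sigma$ spans $N_\R$, then $\Z^\sigma/M$ indexes both the characters of the stabilizer of $[T_N/T^\sigma]$ and the components of the cover \eqref{eq:cover} of $T_M$. By (1), $\Phi$ sends each character to the Bott class of the corresponding component. If $\check\sigma$ spans $M_\R$, the classes in (2) form a basis. Their images are the characters of the stabilizer $M/\sum\Z a_j$, each occurring once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
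Put $\T=\check\jmath_\alpha^{-1}\Phi j_\beta$ for a finite universal $P$. The same construction for the fan of $X_F$ alone gives $\T_F$. For the fan of $\check X_F$ alone it gives $\check\T_F^{-1}$. Part (a) follows from Lemma \ref{lem:j}. Part (b) follows from (1) and (2) above, after normalizing the signs. A product of universal spaces for the two fans is universal for $\cK_F$, and this gives (c).
\end{proof}

We shall need the dual cycle of $\T_F(\cO)$ for arbitrary $\alpha$. Let $Q_F$ be the polyhedron $\{|w_i|\le1\}$ in the positive real locus of $\check O_F$. By Lemma \ref{lem:flow} (i) there is a map $\varpi\colon Q_F\to(N_F)^*_\R$, smooth in the $|w_i|$ and linear in $\alpha$, such that $\langle\varpi,b_i\rangle=-\alpha_i$ wherever $|w_i|\ge2\delta$. By (b) and flatness, $\T_F(\cO)$ is dual to the graph
\begin{equation}\label{eq:graph}
\Gamma_\alpha=\{y\,e^{2\pi\iu\varpi(y)}:y\in Q_F\}.
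\end{equation}
Its $i$-th facet lies in $\{w_i=1\}\cap A^+$.

\section{Mirror symmetry and integral structures}

\subsection{$I$-functions}
For $\ell\in\Q^m$ put $\sigma(\ell)=\{i:\ell_i\notin\Z_{\ge0}\}$. For $v\in C\cap N$ define the $H^*_\orb(X)$-valued series
\[
I_v(q,z)=\sum_{\substack{\sum\ell_ib_i=-v\\ \sigma(\ell)\in\Sigma}}\
\prod_{i=1}^m\left(q_i^{\ell_i+D_i/z}\,
\frac{\prod_{a\le0}(D_i+az)}{\prod_{a\le\ell_i}(D_i+az)}\right)\unit_{\{-\ell\}}.
\]
In the $i$-th factor, $a$ runs over $\ell_i+\Z$. The class $\unit_{\{-\ell\}}$ is the unit of the sector $\sum\{-\ell_i\}b_i$. Apart from the factors $q_i^{D_i/z}$, the series is homogeneous of degree zero for $\deg q_i=\deg z=2$.

Let $\sigma\supset\sigma(\ell)$ be a maximal cone, and let $\phi_\sigma$ be the linear extension of $\phi_h|_\sigma$. For every $h\in\tC$,
\begin{equation}\label{eq:order}
h\cdot(\ell+[v])=\sum_{j\notin\sigma}\ell_j\,(h_j-\phi_\sigma(b_j))+\phi_h(v)-\phi_\sigma(v)\ge0.
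\end{equation}
So $d=\ell+[v]$ lies in $\D$. We call $|d|$ the \emph{order} of the term.

Suppose that $v$ lies in the relative interior of $F$. The terms which survive restriction to $X_F$ have $\sigma(\ell)\subset F$, and hence $\ell_i=0$ for $b_i\notin F$. For such a term, the vector $v+\sum_{j\notin\sigma(\ell)}\ell_jb_j$ is interior to $F$ and lies in the span of $\sigma(\ell)$. So the orbit closure of $\sigma(\ell)$ in $X_F$ is compact. The term contains the factor $\prod_{\ell_i\in\Z_{<0}}D_i\cdot\unit_{\{-\ell\}}$, which is the class of this orbit closure in its sector. Reading it as a class with compact support, we get a series $I^F_v$ with values in $H_c^*(IX_F)$. It satisfies
\begin{equation}\label{eq:IF}
\nu(I_v^F)=I_v|_{X_F},\qquad \nu\colon H^*_c(IX_F)\to H^*(IX_F).
\end{equation}
If all $[v]_i\le1$, the leading coefficient of $I_v^F$ is just the class of a compact orbit closure in $IX_F$. Every such class occurs in this way.

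\subsection{Non-ambient classes}
Put $H_F=H^*(O_F,f)$. For $\gamma\in H_F^*$ consider the composition
\[
\res_{F,\gamma}\colon H^*(IY)\cong H^*(IX,f)\to H^*(IX_F)\otimes H_F\xrightarrow{1\otimes\gamma}H^*(IX_F).
\]
Let $i_{F,\gamma}\colon H_c^*(IX_F)\to H^*(IY)$ be its adjoint for the orbifold pairings.

\begin{proposition}\label{prop:span}
The space $H_F$ is concentrated in degree $n-r$, so $i_{F,\gamma}$ commutes with $\mu$. The images of the maps $i_{F,\gamma}$ span $H^*(IY)$, and $i_{F,\gamma}$ vanishes on $\Ker\nu$.
\end{proposition}
\begin{proof}
For a complex $\cG$ on $X_0$, constructible with respect to the orbits, put $\HH(\cG)=H^*(X_0,\{\Re f<0\};\cG)$. Scaling contracts $X_0$ to its vertex, so $\HH(\cG)$ is the stalk at the vertex of the vanishing cycles of $\cG$ along $f$. By Lemma \ref{lem:flow} (iii), these are supported at the vertex. The vanishing cycle functor is exact on perverse sheaves \cite[Section 10.3]{KS}. Hence $\HH$ is exact on perverse $\cG$, with values in degree zero.

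The inclusion $j\colon O_F\to X_0$ is affine, so $j_!$ and $j_*$ preserve perversity. This proves the first assertion. If $\cG$ is an intersection complex with open stratum $O_F$, it also shows that $\HH(j_!j^!\cG)\to\HH(\cG)$ is surjective and that $\HH(\cG)\to\HH(j_*j^*\cG)$ is injective.

By the decomposition theorem \cite{BBD}, $\cF=R\pi_*\C_{IX}$ is a sum of shifts of such complexes. Therefore, in
\[
\bigoplus_F\HH(j_!j^!\cF)\to H^*(IX,f)\to\bigoplus_F\HH(j_*j^*\cF)=\bigoplus_FH^*(IX_F)\otimes H_F,
\]
the first map is surjective and the second is injective. Injectivity is dual to the spanning assertion. The composition is zero between different faces. On the summand of $F$ it factors through $j^!\cF\to j^*\cF$, which is the constant map $\nu$. So $\res_{F,\gamma}$ takes values in the image of $\nu$, which is the annihilator of $\Ker\nu$.
\end{proof}

Let $\cM$ be a moduli stack of genus zero stable maps to $\PP$ with at least two marked points. The global sections of $V$ on the curves form a vector bundle $\cV$ on $\cM$. The evaluation maps $\varepsilon_i\colon\cV\to\ev_i^*V$ are surjective. The section $\sff$ of $\cV$ induced by $f$ cuts out the stable maps to $Y$, and their virtual class is the localized Euler class $\sff^![\cM]^{\rm vir}$ \cite{KKrP}, \cite[Section 2.4]{I11}. An algebraic cycle class $\xi$ on $\cM$ defines operators on $H^*(IY)$ and on $H^*(IX)=H^*(I\PP)$:
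\begin{align*}
\xi_Y(\alpha)&=\inv^*\ev_{2*}(\ev_1^*\alpha\cap\sff^!\xi),\\
\xi_X(\alpha)&=\inv^*\ev_{2*}\bigl((\ev_1^*\alpha\cup e(\Ker\varepsilon_1))\cap\xi\bigr).
\end{align*}

\begin{proposition}\label{prop:corr}
There are operators $\xi_F$ on $H_c^*(IX_F)$ and $H^*(IX_F)$, commuting with $\nu$, such that
\[
\xi_Y\circ i_{F,\gamma}=i_{F,\gamma}\circ\xi_F,\qquad \xi_X(\alpha)|_{X_F}=\xi_F(\alpha|_{X_F}).
\]
\end{proposition}
\begin{proof}
The total space of $\cV^\vee$ contains the subbundles $E_i=\ev_i^*V^\vee$, $i=1,2$. Each maps properly to $IX$. Let $k$ be the rank of $\Ker\varepsilon_1$. Pull $\xi$ back to $\cV^\vee$, cap it with the Thom classes of $E_1$ and $E_2$, multiply by $(-1)^k$, and push forward to $IX\times IX$. Call the resulting cycle $\Xi$.

This cycle lies on $IX\times_{X_0}IX$. Indeed, suppose that a point of $E_1\cap E_2$ has a non-zero $V_a^\vee$-component. Then every section of $V_a$ on the curve vanishing at one marked point vanishes at the other. So $V_a$ is trivial on the chain of components joining them. Thus the chain lifts to a complete connected curve in $X$ through both image points.

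It follows that $\Xi$ defines an endomorphism of $R\pi_*\C_{IX}$ \cite[Section 8.6]{CG}. We claim that it acts on $H^*(IX,f)$ as $\xi_Y$. Let $\alpha\in H^*(IY)$. Capping with $\ev_1^*\tilde\alpha$ localizes $\xi$ to $\ev_1^{-1}(IY)$, where $\sff$ is a section of $\Ker\varepsilon_1$. There $E_1$ is the zero locus of the tautological section $p$ of $(\Ker\varepsilon_1)^\vee$. On $E_2$ the function $\langle p,\sff\rangle$ is the pull-back of $f$, so we may work relative to $\{\Re\langle p,\sff\rangle<0\}$. On that set the linear homotopy from $p$ to minus the Hermitian dual of $\sff$ has no zero. Hence the Thom class of $E_1$ may be replaced by $(-1)^k$ times the Euler class of $\Ker\varepsilon_1$ localized by $\sff$. What remains is the pull-back to $E_2$ of $\ev_1^*\alpha\cap\sff^!\xi$. This proves the claim. The same computation without supports shows that $\Xi$ acts on $H^*(IX)$ as $\xi_X$.

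The open set $X_F\times O_F$ is the preimage of an open subset of $X_0$. Over this subset, the fiber product is the product of $O_F$ with the corresponding fiber product for $IX_F$. Since $O_F$ is open in an affine space, $\Xi$ is rationally equivalent there to a cycle $\Xi_F\times O_F$. Let $\xi_F$ be the action of $\Xi_F$. This gives the second formula, and also $\res_{F,\gamma}\circ\,\xi_Y=\xi_F\circ\res_{F,\gamma}$. Exchanging the two marked points transposes $\Xi$ and replaces $\xi_Y$, $\xi_F$ by their adjoints. The first formula follows.
\end{proof}

\subsection{Mirror theorem and the mirror isomorphism}\label{subsec:mir}
We call a series in $q$ \emph{regular} if it contains no negative power of $z$. Put
\[
\sfp=\sum_iD_i\log q_i+\pi\iu c_1(V),\qquad J_{v,\gamma}=e^{\pi\iu c_1(V)/z}\,i_{F,\gamma}(I_v^F).
\]

\begin{proposition}\label{prop:mirror}
There is a formal series $\tau(q)=\sfp+O(q)$, with values in the ambient cohomology, such that $L(\tau(q),z)J_{v,\gamma}$ is regular for all $F$, $v$ and $\gamma$.
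\end{proposition}
\begin{proof}
Let $L^\lambda$ be the fundamental solution for $\PP$ twisted by the equivariant Euler class $e_\lambda(V)$. Its coefficients are polynomials in $\lambda$ \cite[Section 2.4]{I11}. In $I_v$, the exponents $\ell_{m_0+k}$ are non-positive integers, because $\varphi_k$ is integral and convex. Let $I_v^\lambda$ be obtained from $e^{\pi\iu c_1(V)/z}I_v$ by replacing $D_{m_0+k}$ with $D_{m_0+k}-\lambda$ in the products over $a$. It is also polynomial in $\lambda$.

For $v_0=(0,1,\dots,1)$, the series $e_\lambda(V)^{-1}I_{v_0}^\lambda$ is a monomial multiple of the extended twisted $I$-function. The theorem of Coates-Corti-Iritani-Tseng \cite{CCIT1}, \cite[Theorem 22]{CCIT2} places this function on the twisted Lagrangian cone. In other words, there is $\tau^\lambda=\sfp+O(q)$ such that
\begin{equation}\label{eq:regular}
L^\lambda(\tau^\lambda,z)\,e_\lambda(V)^{-1}I_v^\lambda\quad\text{is regular}
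\end{equation}
for $v=v_0$. The coefficient of $z^{-1}$ determines $\tau^\lambda$ order by order. So $\tau^\lambda$ is unique, homogeneous and polynomial in $\lambda$. We put $\tau=\tau^0$.

We claim that \eqref{eq:regular} holds for all $v\in C\cap N$. By the quantum differential equation, the property is preserved when $z\partial/\partial q_i$ is applied to $I_v^\lambda$. Adjoin any $\bar v\in\bar N$ as an extra vector, differentiate in the new variable, and set it to zero. This gives \eqref{eq:regular} for $v_0+(\bar v,\varphi(\bar v))$. For $i>m_0$ we have
\[
q_iI^\lambda_{v+b_i}=(zq_i\partial/\partial q_i-\lambda)I_v^\lambda.
\]
So \eqref{eq:regular} for $v$ implies it for $v+b_i$. The converse also holds: among the terms with negative powers of $z$, one of lowest order in $q$ and highest degree in $\lambda$ could not cancel. The claim follows.

Since $\tau$ is ambient, $L(\tau,z)$ is built from $e^{-\tau_{0,2}/z}$ and operators $\xi_Y$. Let $L_X$ and $L_F$ be built in the same way from $\xi_X$ and $\xi_F$. We have $e_\lambda(\cV)=e_\lambda(\Ker\varepsilon_i)\,\ev_i^*e_\lambda(V)$. Hence $e_\lambda(V)L^\lambda e_\lambda(V)^{-1}$ is polynomial in $\lambda$ and equals $L_X$ at $\lambda=0$. Thus $L_Xe^{\pi\iu c_1(V)/z}I_v$ is regular.

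By \eqref{eq:IF} and Proposition \ref{prop:corr}, the negative powers of $z$ in $L_Fe^{\pi\iu c_1(V)/z}I_v^F$ have coefficients in $\Ker\nu$. Now apply $i_{F,\gamma}$ and use Propositions \ref{prop:span} and \ref{prop:corr}.
\end{proof}

\begin{definition}
Let $\eta$ be the toric form given by $(F,v,B)$. Define $\gamma\in H_F^*$ by
\[
\gamma(\Psi(E'))=\pm\iu^c\int_B\tch(\check\T_F^{-1}E'),\qquad E'\in K^*(O_F,f),
\]
with the sign of Theorem \ref{thm:T} (c). Put $J_\eta=J_{v,\gamma}$. The \emph{mirror isomorphism} sends $\eta$ to $\Upsilon_\eta=L(\tau(q),z)J_\eta$.
\end{definition}

As $B$ varies, these $\gamma$ span $H_F^*$. By Proposition \ref{prop:span}, we can choose toric forms, with all $[v]_i\le1$, such that the leading coefficients of the $J_\eta$ are a homogeneous basis of $H^*_\orb(Y)$. We call the corresponding $\Upsilon_\eta$ a \emph{frame}.

In general these series diverge. We fix a sufficiently small $\theta>0$, independent of $R$. The superscript $\tr$ means that only the terms of order at most $\theta/|z|$ are kept. The next lemma is proved in Appendix \ref{app:conv}.

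\begin{lemma}\label{lem:conv}
The series $\tau(q)$ and $L(\tau(q),z)$ converge on $U\times\C^*$. As $z\to0$,
\[
L^{\pm1}=O(e^{1/(100|z|)}),\qquad LJ_\eta^\tr=\Upsilon_\eta^\tr+O(e^{-1/(2|z|)}).
\]
The matrix of a truncated frame is bounded and has bounded inverse. In the semi-positive case, $J_\eta$ and $\Upsilon_\eta$ converge, $\Upsilon_\eta$ is polynomial in $z$, and a frame is a basis for every $z\in\C$.
\end{lemma}

\subsection{Matching the integral structures}

\begin{theorem}\label{thm:main}
For every toric form $\eta$ and every $E\in K^*(Y)$,
\[
\Pi_\eta(\T E)=\bigl(\Upsilon_\eta^\tr(q,-z),\cZ(E)(\tau(q),z)\bigr)_\orb+O(e^{-1/(5z)})\qquad(z\searrow0).
\]
In the semi-positive case, $\Pi_\eta(\T E)=(\Upsilon_\eta(q,-z),\cZ(E)(\tau(q),z))_\orb$. In all cases, $\T$ multiplies $\chi$ by a fourth root of unity on each of $K^0(Y)$ and $K^1(Y)$.
\end{theorem}

\begin{remark}
In the semi-positive case, the theorem says that $\T$ identifies the module spanned by the periods with the module of functionals $E\mapsto(\phi,\cZ(E))_\orb$, $\phi\in H^*_\orb(Y)$. This is an isomorphism of $D$-modules with integral structure. If also $c=0$, then $\Upsilon_\eta=\unit$ for $v=0$, and $K^*(\check X,W)$ is the lattice of Lefschetz thimbles. So we recover \cite[Theorem 4.11]{I09} for trivial generic stabilizer, without its hypothesis on the $K$-group.
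\end{remark}

We deduce the theorem from a computation for the toric orbifolds $X_F$.

\begin{theorem}\label{thm:toric}
Let $v$ be a lattice point in the relative interior of $F$. Let $E\in K^0(X_F)$, and let $\Gamma_E$ be the dual cycle of $\T_FE$. Then
\[
(2\pi z)^{-r/2}\int_{\Gamma_E}e^{-W/z}y^v\omega_F
=\bigl(I_v^{F,\tr}(q,-z),z^{-\mu}z^\rho\Psi(E)\bigr)_\orb+O(e^{-1/(5z)}).
\]
In the semi-positive case, the integral over the prolonged cycle equals the untruncated series.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:toric}]
Write $\tilde E|_F=\sum_aE_a\otimes E'_a$. Since $\eta$ pulls back to zero outside $\check O_F\times B$, the period depends only on $(\T E)|_F$. By Theorem \ref{thm:T} (c), it equals
\[
\pm\sum_a(2\pi z)^{-r/2}\int_{\Gamma_{E_a}}e^{-W/z}y^v\omega_F\cdot\int_B\tch(\check\T_F^{-1}E_a').
\]
The class $\Psi$ commutes with restriction to open sets and with products. So Theorem \ref{thm:toric}, Lemma \ref{lem:dimred} and the definition of $\gamma$ turn this, up to the stated error, into
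\[
\bigl(I_v^{F,\tr}(-z),z^{-\mu}z^\rho\res_{F,\gamma}(e^{-\pi\iu c_1(V)}\Psi(E))\bigr)_\orb
=\bigl(J_\eta^\tr(-z),z^{-\mu}z^\rho\Psi(E)\bigr)_\orb.
\]
Here we used that $\res_{F,\gamma}$ commutes with $\mu$ and $\rho$, and that $z^{-\mu}c_1(V)=z^{-1}c_1(V)z^{-\mu}$. Now apply $L(\tau(q),-z)$ and $L(\tau(q),z)$ to the two arguments and use Lemma \ref{lem:conv}. In the semi-positive case each step is exact. The assertion on $\chi$ is proved in Appendix \ref{app:pairing}.
\end{proof}

\subsection{Equivariant perturbation and Brion's formula}
We now prove Theorem \ref{thm:toric}. Only the indices with $b_i\in F$ occur, and we may assume $r>0$. Replacing $\log q$ by $\log q-2\pi\iu D$ has the same effect as tensoring $E$ with $\cO(D)$. On the left this is Theorem \ref{thm:T} (a), and on the right it holds term by term. So it suffices to treat $E=\cO$ and the cycle $\Gamma_\alpha$ of \eqref{eq:graph}.

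For a maximal cone $\sigma$ in $F$, let $|G_\sigma|$ be the order of the stabilizer of its fixed point. For $\lambda\in N_F\otimes\C$ write $\lambda=\sum_{i\in\sigma}\lambda_i^\sigma b_i$. Suppose that $\Re\lambda$ is interior to $F$ and that no $\lambda_i^\sigma$ is zero. Brion's formula \cite{Brion} reads
\begin{equation}\label{eq:brion}
\int_{\Gamma_\alpha}y^\lambda\omega_F=\sum_\sigma\frac1{|G_\sigma|}\prod_{i\in\sigma}\frac{q_i^{-\lambda_i^\sigma}}{\lambda^\sigma_i}.
\end{equation}
For $\alpha=0$ this is the integral of an exponential over the polyhedron $Q_F$. The general case follows by analytic continuation. Indeed, the facets of $\Gamma_\alpha$ lie in the complex hypersurfaces $w_i=1$, so the integral is holomorphic in $\log q$.

Put $t=1/z$ and perturb $v$ to $v+\varsigma$. Here $\varsigma$ runs over a small circle about $0$ in a generic complex line of $N_F\otimes\C$. Expand $e^{-tW}$ in its Taylor series and apply \eqref{eq:brion} to each term. The denominators stay away from zero, so the sum for each $\sigma$ converges absolutely. Summing first over the exponents of the $w_i$ with $i\in\sigma$, we obtain
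\begin{equation}\label{eq:exact}
\int_{\Gamma_\alpha}e^{-tW}y^{v+\varsigma}\omega_F
=\sum_\sigma\frac1{|G_\sigma|}\sum_{\sigma(\ell)\subset\sigma}\
\prod_{j\notin\sigma}\frac{(-tq_j)^{\ell_j}}{\ell_j!}\prod_{i\in\sigma}q_i^{-s_i}\,\mathsf g(s_i).
\end{equation}
Here $\sum\ell_ib_i=-v$, $s_i=\varsigma_i^\sigma-\ell_i$, and
\[
\mathsf g(s)=\sum_{k\ge0}\frac{(-t)^k}{k!\,(s+k)}=t^{-s}\Gamma(s)-\int_1^\infty e^{-tx}x^{s-1}dx.
\]

Put $k=\sum_{j\notin\sigma}\ell_j$. By \eqref{eq:order}, the order of a term is comparable to $k$, up to an additive constant. Its monomial in $q$ is at most $e^{-Rk}$ times that of the term $k=0$. The first expression for $\mathsf g$ gives $\mathsf g(s_i)=O(e^t)$. Hence, for some $\theta'>0$ independent of $R$, the terms of order greater than $\theta t$ contribute $O(e^{(m+r-R\theta')t})$. This is $O(e^{-t})$ for large $R$.

In the remaining terms $|s_i|$ is at most a constant times $\theta t$. For small $\theta$, the integral over $[1,\infty)$ is then $O(e^{-t})$, and Stirling's formula gives $t^{-s_i}\Gamma(s_i)=O(e^{t/(4r)})$. The other factors sum to $O(\exp(me^{-R}t))$. So we may replace $\mathsf g(s_i)$ by $t^{-s_i}\Gamma(s_i)$ at the cost of $O(e^{-t/2})$.

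It remains to identify the term of a fixed $\ell$. After multiplication by $(2\pi z)^{r/2}$, both versions of this term depend only on $q/z$, so we take $z=1$. Give $D_i$ the equivariant weight $\varsigma_i^\sigma$ at the fixed point $\sigma$ if $i\in\sigma$, and weight zero otherwise. The $\ell$-term of $I_v^F(q,-1)$ restricts at $\sigma\supset\sigma(\ell)$ to
\[
\prod_{j\notin\sigma}\frac{(-q_j)^{\ell_j}}{\ell_j!}
\prod_{i\in\sigma}\frac{q_i^{-s_i}\,\Gamma(s_i)}{\Gamma(\varsigma_i^\sigma+\{-\ell_i\})}.
\]
It is paired with the $\hGamma$-class of the inverse sector, which restricts to
\[
\prod_{i\in\sigma}\Gamma(1-\{\ell_i\}+\varsigma_i^\sigma)
=\prod_{i\in\sigma}\Gamma(\varsigma_i^\sigma+\{-\ell_i\})\prod_{i\in\sigma,\ \ell_i\in\Z}\varsigma_i^\sigma.
\]
The last product is the Euler class of the sector at $\sigma$. By the localization formula, the sum over $\sigma$ of the $\ell$-terms of \eqref{eq:exact}, with $\Gamma$ in place of $\mathsf g$, is the equivariant pairing of these two classes. This is an integral over a compact substack, so it is holomorphic at $\varsigma=0$. Averaging over the circle proves the first assertion.

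In the semi-positive case, take $\log q$ real and apply the estimate to $(q/T,z/T)$ with $T\to\infty$. This is allowed because $q/T\in U$. The estimate is uniform on $U$, except for the monomials of the terms $k=0$, which grow like a power of $T$. The domains exhaust the positive real locus and the truncation disappears. The exact formula follows, and it extends to all $\log q$ by analytic continuation. \qed

\section{Stokes filtrations and Hodge filtrations}

\subsection{Rationality of the Stokes filtration}
The Stokes filtration along a ray filters flat sections by their exponential decay as $z\to0$. By homogeneity, $\cZ(E)(\tau(tq),tz)=t^{-\mu}\cZ(E)(\tau(q),z)$. So it suffices to consider the ray $z>0$ for all $q$. By Lemma \ref{lem:conv}, all decay rates lie in $[-\frac1{100},\frac1{100}]$.

\begin{theorem}\label{thm:stokes}
For $E\in K^*(Y)_\C$ and $|a|<\frac1{10}$, the following are equivalent.

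{\rm(i)} $\cZ(E)(\tau(q),z)=O(e^{-a'/z})$ as $z\searrow0$, for some $a'>a$.

{\rm(ii)} $\T E$ restricts to zero in $K^*(\check Z\cap\{\Re W\le a\},A^-)_\C$.

\noindent In particular, the Stokes filtrations are defined over $K^*(Y)\otimes\Q$.
\end{theorem}
\begin{proof}
We may assume that $E$ has pure parity. Suppose that (ii) holds. By \eqref{eq:support}, each period of $\T E$ is an integral over a compact chain in $\{\Re W>a\}$. Theorem \ref{thm:main}, applied to a frame, gives (i).

Suppose that (ii) fails. Then $e^{\pi\iu\mu}\Psi(\T E)$ is non-zero on a relative cycle in $\{\Re W\le a\}$. This is the dual cycle of a class for the potential $-W$. By \eqref{eq:support}, that class vanishes on $\{\Re(-W)\le-a-\epsilon\}$ for small $\epsilon>0$. So there is $E'$ such that $\chi(\T E',\T E)\ne0$ and such that $\rot\T E'$ satisfies (ii) for $-W$ and $-a-\epsilon$. By the first part, $\cZ(E')(\tau(q),e^{\pi\iu}z)=O(e^{(a+\epsilon)/z})$. By \eqref{eq:chi} and Theorem \ref{thm:main}, its pairing with $\cZ(E)$ is a non-zero constant. Hence (i) fails.
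\end{proof}

\subsection{Batyrev-Borisov pairs}
Suppose that $0\in\Delta_k$, that $\Delta_1+\dots+\Delta_c$ is reflexive, and that the $\bar b_i$ lie on the boundary of its polar polytope. By \cite{BB}, the cones $C$ and $C^\vee$ then play symmetric roles. We choose $\check\Sigma$ so that $\check X$ is the total space of the bundle $\check V^\vee\to\check\PP$ given by the dual nef partition. Then $W$ cuts out the Batyrev-Borisov mirror $\check Y_q\subset\check\PP$. The model is semi-positive, and \eqref{eq:dimred} gives $K^*(\check X,W)\cong K^*(\check Y_q)$. For $j\in\Z$ put
\begin{align*}
\cF_A^j&=\{E\in K^*(Y)_\C:\cZ(E)(\tau(q),1)\in H_\orb^{\le\dim Y-j}(Y)\},\\
\cF_B^j&=\{\check E\in K^*(\check Y_q)_\C:\tch(\check E)\in\textstyle\bigoplus_{p-p'\ge j}H^{p,p'}(I\check Y_q)\}.
\end{align*}

\begin{theorem}\label{thm:CY}
The flat isomorphism $\T\colon K^*(Y)\to K^{*+\dim Y}(\check Y_q)$ maps $\cF_A^j$ onto $\cF_B^j$ for all $j$. If $Y$ and $\check Y_q$ are smooth threefolds with $b_1=0$, it induces an isomorphism of variations of Hodge structure
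\[
K^0(Y)/\text{\rm torsion}\cong H^3(\check Y_q,\Z)/\text{\rm torsion},
\]
which takes the Euler pairing to the intersection form up to sign.
\end{theorem}
\begin{proof}
Let $\eta$ be a toric $r$-form on $S$, and let $k=\sum_i[v]_i$. Then $\eta$ has weight $k$ under scaling of the fibers of $\check X$. We claim that $\Pi_\eta$ vanishes on $\cF_B^j$ for $j>2k-r$.

The orbifold $S$ is the total space of a vector bundle over a projective toric stack, and $W$ is a transverse section of the dual bundle. By \eqref{eq:dimred}, the mixed Hodge structures $H^*(S,W^{-1}(\pm1))$ are Tate twists of the cohomology of its zero locus. By the proof of Lemma \ref{lem:dimred}, their pairing is the Poincar\'e pairing up to sign. Restriction, Tate twists and Todd classes preserve $p-p'$. So it suffices to show that the functional $\Gamma\mapsto\int_\Gamma e^{-W}\eta$ lies in step $r-k$ of the Hodge filtration on $H^r(S,W^{-1}(1))$.

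This is clear for $F=0$. Otherwise $k\ge1$. Represent the prolonged cycle by the cone $\R_{\ge0}\cdot\partial\Gamma$ and a chain in the zero section, where $\eta$ pulls back to zero. With $\mathsf e$ the scaling vector field, integration along the rays gives
\[
\int_\Gamma e^{-W}\eta=(k-1)!\int_{\partial\Gamma}\frac{\iota_{\mathsf e}\eta}{W^k}.
\]
The level set $W^{-1}(1)$ is the complement of the smooth divisor $\{W=0\}$ in the projectivization of $S$. The integrand is a closed $(r-1)$-form with a pole of order at most $k$ along this divisor. Its class lies in step $r-k$ of the Hodge filtration \cite[3.1.11]{De}. The connecting map to $H^r(S,W^{-1}(1))$ preserves this filtration, and the claim follows.

The section $q^{[v]}\Upsilon_\eta$ is homogeneous of degree $\dim Y+2k-r$, and all $q^d$, $d\in\D$, have degree zero. So at $z=-1$ the members of a frame with $2k-r<j$ span $H_\orb^{<\dim Y+j}(Y)$. The claim and Theorem \ref{thm:main} now give $\cF_B^j\subset\T\cF_A^j$. On both sides, $\dim\cF^j+\dim\cF^{1-j}$ is the total dimension, by Poincar\'e duality and by Hodge symmetry respectively. Hence equality holds.

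Let $\check Y_q$ be a smooth threefold with $b_1=0$. The Atiyah-Hirzebruch differential $H^3\to H^6=\Z$ is torsion, hence zero. So the Chern character identifies $K^1/\text{torsion}$ with $H^3(\check Y_q,\Z)/\text{torsion}$. On this group $\chi$ is $\pm\iu$ times the intersection form. The last assertion follows from Theorem \ref{thm:main} and Lemma \ref{lem:dimred}.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:flow}}\label{app:flow}
We use the notation of $g=W$. The case of $f$ is the same, and it is semi-positive because the $a_j$ lie in an affine hyperplane.

(i) Suppose that $I$ is not a cone, and put $b=\sum_{i\in I}b_i$. Then $d=\sum_{i\in I}e_i-[b]$ is a non-zero element of $\D$, and
\[
\prod_{i\in I}|w_i|=|q^d|\prod_k|w_k|^{[b]_k}.
\]
For $\|w\|\le2$ and large $R$, this is less than $\delta^{|I|}$.

(ii) The sets $\{w_i\ne0\ (i\in\sigma),\ |w_i|<2\delta\ (i\notin\sigma)\}$, $\sigma\in\Sigma$, cover $\{\|w\|\le2\}$. On each of them, the Lie algebra of the torus moves the $\log w_i$, $i\in\sigma$, independently. By a partition of unity we get functions $\xi,\zeta$ with values in this Lie algebra, bounded independently of $\delta$, such that
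\[
\xi w_i=|w_i|,\qquad \zeta w_i=w_i\qquad\text{wherever }|w_i|\ge2\delta.
\]
Their flows are equivariant and preserve the orbits. For small $\delta$ we have $|\zeta g-g|\le\frac1{100}$, and $\xi\Re g\ge\frac9{10}\|w\|$ where $\|w\|\ge\frac1{16m}$. Multiply $\xi$ by a cut-off function which is $0$ for $\|w\|\le\frac1{16m}$ and $1$ for $\|w\|\ge\frac1{8m}$.

For $0\le t\le\frac1{50}$ define $\Theta_t\colon Z\to Z$ as follows. Flow along $\xi$ for time $t$, and then along $-\zeta$ for time $s=\max(0,\log\|w\|)\le t$.

If $s=0$, then $\Re g$ does not decrease, and on $A^+$ it increases by at least $t/(8m)$. If $s>0$, the largest terms $w_i$ have moved horizontally to the right and have grown in modulus. So their real parts are positive, and the image lies in $\partial^+$. Moreover, if initially $\Re g\ge a$ with $a\le\frac14$, then finally
\[
\Re g\ge e^{-s}(a+\tfrac45t)-\tfrac s{100}\ge a+\tfrac t2.
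\]
Points of $\partial^+$ have $s>0$ for $t>0$. Since $\Re g$ is bounded on $Z$, a high iterate of $\Theta_{1/50}$ sends $A^+\cup\partial^+$ into $A^+\cap\partial^+$. For the other sign use $-\xi$.

(iii) Now $q/T\in U$ for $T\ge1$. So (i) holds everywhere, with threshold $\delta\max(1,\|w\|)$. Then $\xi$ and $\zeta$ can be defined everywhere, and they are complete because they are bounded. The inequality for $\xi\Re g$ excludes critical points. Let $B^-$ be the union of the forward $\zeta$-orbits of $\partial^-$. The pair $(\cX,B^-)$ retracts to $(Z,\partial^-)$. The flow of $-\xi$ preserves both $B^-$ and $\{\Re g\le-a\}$. It carries a compact subset of either set into their intersection, since $\Re g\to-\infty$ along it. Together with (ii) this gives the equivalence. \qed

\subsection{Proof of Lemma \ref{lem:conv}}\label{app:conv}
Write a power series in $q$ as $x=\sum_{s\ge0}x_s$, where $x_s=\sum_{|d|=s}\sum_kx_{d,k}q^dz^k$. For $s\ge1$ put $\|x_s\|=\sum|x_{d,k}|s^{-k}$. Let $\cG$ be the set of series with $x_0\in\C[z]$ for which there is a constant $K$ such that $|k|\le Ks$ and $\|x_s\|\le K^s$ for all $s\ge1$. This is a ring, because $(s/s')^{Ks'}\le e^{Ks}$ for $s'\le s$. On the subring $\cG_+$ of regular series the norms are submultiplicative. Hence a matrix over $\cG_+$ with leading term $1$ is invertible over $\cG_+$.

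A term of $I_v$ of order $s$ has $\sum|\ell_i|=O(s)$. At $|z|=1/s$, each linear factor in its numerator is bounded, and its inverted denominator is $e^{O(s)}$ because $s^j/j!\le e^s$. So $q^{[v]}e^{-\sfp/z}J_\eta$ has entries in $\cG$.

Let $\sfI=1+O(q)$ be the matrix with these columns for a frame. Write $L=\sfS e^{-\sfp/z}$ and $\Upsilon=\sfS\sfI$. Since $\sfS$ is unitary,
\[
\sfI(-z)^\dagger\sfI(z)=\Upsilon(-z)^\dagger\Upsilon(z).
\]
The left side has entries in $\cG$ and the right side is regular. So this matrix is invertible over $\cG_+$, and $\sfI^{-1}$ has entries in $\cG$.

Let $\partial=\sum h_iq_i\partial/\partial q_i$, $p=\partial\sfp$, and $\sfA=(\partial\tau)\circ_\tau$. The quantum differential equation gives
\[
(z\partial+\sfA)\Upsilon=\Upsilon\Omega,\qquad \Omega=\sfI^{-1}(z\partial+p)\sfI.
\]
The first equation shows that $\Omega$ is regular, so $\Omega$ has entries in $\cG_+$. In order $s$ it reads
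\[
(sz+\operatorname{ad}p)\Upsilon_s+\sfA_s=\sum_{0<j\le s}\Upsilon_{s-j}\Omega_j-\sum_{0<j<s}\sfA_j\Upsilon_{s-j}.
\]
As $\sfA_s$ does not depend on $z$, the matrices $\Upsilon_s$ and $\sfA_s$ are the quotient and remainder of the right side on division by $sz+\operatorname{ad}p$. Since $\operatorname{ad}p$ is nilpotent, this division is bounded in our norm, uniformly in $s$. So the numbers $y_s=\|\Upsilon_s\|+\|\sfA_s\|$ satisfy
\[
y_s\le K\Bigl(\|\Omega_s\|+\sum_{0<j<s}(\|\Omega_j\|+y_j)\,y_{s-j}\Bigr).
\]
The majorant series solves a quadratic equation with convergent coefficients. Hence $y_s$ grows at most exponentially. Thus $\sfA$ and $\partial\tau=\sfA\unit$ converge. Moreover $\Upsilon$ and $\sfS=\Upsilon\sfI^{-1}$ have entries in $\cG$.

For $x\in\cG$ and $q\in U$ we have
\[
|x_s|\le(Ke^{-R})^s\max_k(s|z|)^k,
\]
where $k$ runs over the exponents that occur. Only $k\le0$ occurs in $\sfS$. So $\sfS$ converges, and $\sfS-\sfS^\tr=O(e^{-1/|z|})$ for large $R$. The inequality $(\epsilon/(s|z|))^s\le e^{\epsilon/|z|}$, with $\epsilon$ small, gives $x^\tr=O(e^{1/(200|z|)})$ for large $R$. For $x,x'\in\cG$, the difference $x^\tr x'^{\,\tr}-(xx')^\tr$ involves only orders with $\theta<s|z|\le2\theta$. So it is $O(e^{-1/|z|})$. These estimates and unitarity give the two displayed bounds of the lemma. Since $\Upsilon$ is regular, $\Upsilon^\tr$ is uniformly close to $1$.

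In the semi-positive case all $q^d$, $d\in\D$, have non-negative degree. By homogeneity, the powers of $z$ in $J_\eta$ and $\Upsilon_\eta$ are bounded above, so both converge. Finally, $\det\Upsilon$ is regular of degree zero, so it does not depend on $z$. \qed

\subsection{Matching the pairings}\label{app:pairing}
We work with the dual form $\chi^*$, which also makes sense for the non-compact pieces $X_F$ and $(O_F,f)$. Write two functionals on the $K$-group as $\langle e^{\pi\iu\rho}\Psi(\cdot),\Gamma\rangle$ and $\langle e^{\pi\iu\mu}\Psi(\cdot),\Gamma'\rangle$, where $\Gamma,\Gamma'$ are compact relative cycles. Their pairing $\chi^*$ is the intersection number of $\rot\Gamma$ and $\inv\Gamma'$. When $Z$ is compact, $\chi^*$ is the inverse of $\chi$, up to a sign depending only on the parity. The transpose of restriction to an open subset preserves $\chi^*$.

First suppose that $X_F$ is compact, and take $\alpha=0$. Let $D$ be sufficiently ample. The class $\rot\T_F\cO(D)$ is dual to the graph \eqref{eq:graph} of a map $\varpi$ with $\langle\varpi,b_i\rangle=D_i+\frac12$ on the $i$-th facet. Here $D_i$ denotes the $i$-th entry of $D\in\Z^m$. This map has degree one onto the polytope $\{\langle\cdot,b_i\rangle\le D_i+\frac12\}$. So the graph meets the positive real locus, with multiplicities, once for each lattice point of the polytope. The number of these points is the Euler characteristic of $\cO(D)$.

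Each point has the sign $\epsilon^r(-1)^{r(r-1)/2}$, where $\epsilon=\pm1$ is fixed by the orientation conventions. Also, $\Psi=\iu^{r/2}\operatorname{ch}$ on these classes. Such $\cO(D)$ span $K^0(X_F)_\C$, and both pairings are invariant under simultaneous tensoring by a line bundle. Hence $\T_F$ multiplies $\chi$ by
\[
\epsilon_r=(\epsilon\iu)^r(-1)^{r(r-1)/2}.
\]
This is $1$ for even $r$ and $\epsilon\iu$ for odd $r$.

If $X_F$ is not compact, choose a lattice vector $b_0$ with $-b_0$ interior to $F$. Cut $Q_F$ by a distant hyperplane with normal $b_0$. The result is a simple polytope, which defines a projective toric compactification of $X_F$. The complement of the new facet is universal for the fan of $X_F$. Restriction to the part over this complement is an open restriction on both sides, and it commutes with T-duality. So in all cases the transpose of $\T_F$ multiplies $\chi^*$ by $\epsilon_r$, up to the sign depending on parity. The same holds for $\check\T_F$, with $\epsilon_{n-r}$.

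By Proposition \ref{prop:span}, the dual of $K^*(X,f)_\C$ is spanned by functionals factoring through the maps $|_F$. By Theorem \ref{thm:T} (c), they correspond to the functionals factoring through $|_F$ on the mirror. On either side, the functionals for different faces are given by cycles over different orbits of the affinization. So they are orthogonal. For a single face, $\chi^*$ is the tensor product of the forms of the two factors, one of which is even. Thus on the part of $F$ the two forms differ by $\pm\epsilon_r/\epsilon_{n-r}$. This constant depends only on the parity of $r$, and that part has parity $n-r$. Together with Lemma \ref{lem:dimred}, this completes the proof of Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{AGIS} M. Abouzaid, S. Ganatra, H. Iritani, N. Sheridan, \emph{The Gamma and Strominger-Yau-Zaslow conjectures: a tropical approach to periods}, Geom. Topol. 24 (2020).
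\bibitem{AR} A. Adem, Y. Ruan, \emph{Twisted orbifold $K$-theory}, Comm. Math. Phys. 237 (2003).
\bibitem{AFW} K. Aleshkin, B. Fang, J. Wang, \emph{Mirror symmetric Gamma conjecture for toric GIT quotients via Fourier transform}, arXiv:2501.14222.
\bibitem{BB} V. Batyrev, L. Borisov, \emph{Dual cones and mirror symmetry for generalized Calabi-Yau manifolds}, in: Mirror Symmetry II, 1997.
\bibitem{BK} V. Batyrev, M. Kreuzer, \emph{Integral cohomology and mirror symmetry for Calabi-Yau 3-folds}, in: Mirror Symmetry V, 2006.
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{BH} L. Borisov, R. P. Horja, \emph{Mellin-Barnes integrals as Fourier-Mukai transforms}, Adv. Math. 207 (2006).
\bibitem{BM} L. Borisov, A. Mavlyutov, \emph{String cohomology of Calabi-Yau hypersurfaces via mirror symmetry}, Adv. Math. 180 (2003).
\bibitem{BEM} P. Bouwknegt, J. Evslin, V. Mathai, \emph{T-duality: topology change from $H$-flux}, Comm. Math. Phys. 249 (2004).
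\bibitem{Brion} M. Brion, \emph{Points entiers dans les poly\`edres convexes}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{BS} U. Bunke, T. Schick, \emph{On the topology of T-duality}, Rev. Math. Phys. 17 (2005).
\bibitem{CG} N. Chriss, V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{Cl} P. Clarke, \emph{Duality for toric Landau-Ginzburg models}, arXiv:0803.0447.
\bibitem{CCIT1} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. 151 (2015).
\bibitem{CCIT2} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Some applications of the mirror theorem for toric stacks}, Adv. Theor. Math. Phys. 23 (2019), arXiv:1401.2611.
\bibitem{CCIT3} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom. 114 (2020).
\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
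\bibitem{FZ} B. Fang, P. Zhou, \emph{Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry}, arXiv:1903.05300.
\bibitem{FHT} D. Freed, M. Hopkins, C. Teleman, \emph{Loop groups and twisted $K$-theory I}, J. Topol. 4 (2011).
\bibitem{Han} Z. Han, \emph{Central charges in local mirror symmetry via hypergeometric duality}, preprint, 2024.
\bibitem{HL} A. Harder, S. Lee, \emph{Irregular Hodge numbers of stacky Clarke mirror pairs}, arXiv:2408.09016.
\bibitem{HS} T. Hausel, B. Sturmfels, \emph{Toric hyperk\"ahler varieties}, Doc. Math. 7 (2002).
\bibitem{Hosono} S. Hosono, \emph{Central charges, symplectic forms, and hypergeometric series in local mirror symmetry}, in: Mirror Symmetry V, 2006.
\bibitem{I07} H. Iritani, \emph{Convergence of quantum cohomology by quantum Lefschetz}, J. Reine Angew. Math. 610 (2007).
\bibitem{I09} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009), arXiv:0903.1463.
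\bibitem{I11} H. Iritani, \emph{Quantum cohomology and periods}, Ann. Inst. Fourier 61 (2011), arXiv:1101.4512.
\bibitem{I20} H. Iritani, \emph{Global mirrors and discrepant transformations for toric Deligne-Mumford stacks}, SIGMA 16 (2020), 032.
\bibitem{IMM} H. Iritani, E. Mann, T. Mignon, \emph{Quantum Serre theorem as a duality between quantum $D$-modules}, arXiv:1412.4523.
\bibitem{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{KKP} L. Katzarkov, M. Kontsevich, T. Pantev, \emph{Hodge theoretic aspects of mirror symmetry}, Proc. Sympos. Pure Math. 78 (2008).
\bibitem{KKrP} B. Kim, A. Kresch, T. Pantev, \emph{Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee}, J. Pure Appl. Algebra 179 (2003).
\bibitem{SS} F. Sanda, Y. Shamoto, \emph{An analogue of Dubrovin's conjecture}, Ann. Inst. Fourier 70 (2020).
\bibitem{Sh} M. Shoemaker, \emph{Narrow quantum $D$-modules and quantum Serre duality}, arXiv:1811.01888.
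\bibitem{Tr} D. Treumann, \emph{Complex $K$-theory of mirror pairs}, arXiv:1909.03018.
\bibitem{Ya} Y. Yamamoto, \emph{Lifts of cycles in tropical hypersurfaces and the Gamma conjecture}, arXiv:2602.08666.
\end{thebibliography}

\end{document}
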